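\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\LP}{LP}
\DeclareMathOperator{\IP}{IP}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\spn}{span}

\title{A Proximity Bound with Exponent $11/12$\\ Given Integral Constraints and Bounded Subdeterminants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $x^*$ be an optimal vertex of $\max\{c^\top x: Ax\le b\}$, where $A\in\Z^{m\times n}$ and $b\in\Z^m$, and let $\Delta$ bound the subdeterminants of $A$. If the integer program is feasible, then it has an optimal solution within $\ell_\infty$-distance $n\Delta$ of $x^*$, by a theorem of Cook, Gerards, Schrijver, and Tardos. Celaya, Kuhlmann, Paat, and Weismantel lowered the factor $n$ to $n/2$ and then to $(4n+2)/9$. We prove the bound $\Delta^3\min\{n^{11/12},m^{5/6}\}$, up to a factor polylogarithmic in $n$.
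\end{abstract}

\section{Introduction.}

Let $A\in\Z^{m\times n}$ have rank $n$. For $b\in\Q^m$ and $c\in\Q^n$ consider
\begin{align*}
\LP(A,b,c)&:=\max\{c^\top x:\ Ax\le b,\ x\in\R^n\},\\
\IP(A,b,c)&:=\max\{c^\top x:\ Ax\le b,\ x\in\Z^n\}.
\end{align*}
A \emph{proximity} bound limits the distance from an optimal vertex of the first problem to a nearest optimal solution of the second. It therefore limits the region that remains to be searched once the relaxation is solved. Write $\Delta_k(A)$ for the largest absolute value of a $k\times k$ minor of $A$. The classical bound is the following, in the form recorded in~\cite{CKPW1}.

\begin{theorem}[Cook et al.~\cite{CGST}]\label{thm:cook}
If $x^*$ is an optimal vertex of $\LP(A,b,c)$ and $\IP(A,b,c)$ is feasible, then some optimal solution $z^*$ of $\IP(A,b,c)$ satisfies $\|x^*-z^*\|_\infty\le n\,\Delta_{n-1}(A)$.
\end{theorem}

For fractional $b$ the factor $n$ is needed even when $A$ is totally unimodular~\cite[Section 17.2]{Sch}. For integral $b$, Celaya, Kuhlmann, Paat, and Weismantel replaced it by $n/2$ in~\cite{CKPW1} and by $(4n+2)/9$ in~\cite{CKPW2}. Both papers add up estimates over faces of dimension at most three, so their bounds remain linear in $n$.

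Paat, Weismantel, and Weltge~\cite{PWW} conjectured that no dependence on $n$ is needed. Such bounds are known for bimodular matrices~\cite{VC} and for strictly $\Delta$-modular matrices~\cite{CKPW1,NSZ}. For programs in standard form there are also bounds in terms of the number of equations~\cite{EW,LPSX} or a Gram determinant~\cite{AAJO}, and sharp bounds for one or two equations~\cite{KX}.

Our main result lowers the exponent of $n$, with no structural assumption on $A$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $n\ge2$, $b\in\Z^m$, $c\in\Q^n$, and $\Delta:=\max\{\Delta_{n-1}(A),\Delta_n(A)\}$. If $x^*$ is an optimal vertex of $\LP(A,b,c)$ and $\IP(A,b,c)$ is feasible, then some optimal solution $z^*$ of $\IP(A,b,c)$ satisfies
\[
\|x^*-z^*\|_\infty\le C\,\Delta^3\,\min\{n^{11/12},\,m^{5/6}\}\,(\ln n)^{14}.
\]
\end{theorem}

For fixed $\Delta$ this is $n^{11/12+o(1)}$ in general, and $n^{5/6+o(1)}$ when there are $O(n)$ constraints. We do not settle the conjecture of~\cite{PWW}. Our bound is also cubic in $\Delta$, so the bound of~\cite{CKPW2} remains better when $\Delta$ is large compared with $n$.

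The proof has four parts. In Section~\ref{sec:select} we show that a large distance yields many circuits that do not overlap on constraints with little room. In Section~\ref{sec:split} we split a circuit into lattice vectors with entries in $\{0,1\}$ outside an exceptional set of constraints. In Section~\ref{sec:label} we show that the errors on this set are governed by short integer labels. In Section~\ref{sec:assemble} we find zero sums of labels and assemble them into an integer point.

\subsection{Preliminaries and notation.}

Put $\ell:=\ln n$. By Theorem~\ref{thm:cook} we may assume that $\Delta\le n$ and that $n$ exceeds a large absolute constant. All implied constants are absolute, and \emph{w.h.p.}\ means with probability $1-o(1)$ as $n\to\infty$. Let $q$ be a power of two with $\max\{2,\Delta\}\le q\le2\Delta$.

Among the optimal integer solutions, let $z^*$ minimize the total slack of the constraints tight at $x^*$. Negate each row of $A$ on which $A(x^*-z^*)$ is negative, and delete repeated rows. With this matrix set
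\[
L:=A\R^n,\qquad \Lambda:=A\Z^n,\qquad y:=A(x^*-z^*)\ge0 .
\]
Then
\begin{equation}\label{eq:empty}
\{z\in\Lambda:\ 0\le z\le\lceil y\rceil\}=\{0\}.
\end{equation}
Indeed, suppose $Av\ne0$ lies in this set. Then $z^*+v$ is feasible, because $b$ is integral. It is optimal, because $c$ is a nonnegative combination of the tight rows. Its total slack on these rows is smaller, because they have rank $n$. This contradicts the choice of $z^*$.

Let $D:=\|x^*-z^*\|_\infty$, which we assume is positive. Choose a linear form $\alpha(Ax)=\pm x_i$ on $L$ with $\alpha(y)=D$. We call the elements of $[m]$ \emph{rows} and regard them as coordinate forms on $L$. Independence, bases, and the rank $\rk$ of sets of rows refer to these forms.

A \emph{circuit} is a primitive nonzero vector $u\in\Lambda$ with inclusion-minimal support. Cramer's rule gives $\|u\|_\infty\le\Delta$ and $|\alpha(u)|\le\Delta$. Every $x\in L$ has a \emph{conformal decomposition}: it is a positive combination of at most $n$ circuits whose nonzero entries have the same signs as the corresponding entries of $x$. If $0\le x\le y$, then all coefficients are less than $1$ by~\eqref{eq:empty}. In particular, $D\le n\Delta$.

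For a lattice or subspace $\Gamma$ with coordinate set $E$, let $\Gamma[Z]$ consist of its vectors supported in $Z$, and let $\Gamma|_P$ be its projection onto the coordinates in $P$. A lattice obtained from $\Lambda$ by such operations is \emph{derived}. Let $\delta(\Gamma)$ be the largest absolute maximal minor of a basis matrix of the lattice $\Gamma$, with $\delta(\{0\}):=1$. Extending a basis of $\Gamma[Z]$ to one of $\Gamma$ gives a block triangular matrix, and hence
\begin{equation}\label{eq:mult}
\delta(\Gamma[Z])\cdot\delta(\Gamma|_{E\setminus Z})\le\delta(\Gamma).
\end{equation}
So $\delta(\Gamma)\le\Delta$ for every derived lattice.

Lee, Paat, Stallknecht, and Xu~\cite{LPSX} proved that an integer matrix with $d$ columns, rank $d$, and maximal minors at most $\Delta$ in absolute value has at most $\frac12(d^2+d)\Delta^2$ nonzero rows that are distinct up to sign. Thus
\begin{equation}\label{eq:count}
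\text{a derived lattice of rank $d$ has at most $2\Delta^2d^2+1$ distinct coordinate forms.}
\end{equation}
In particular, $m\le3n^4$. We often use the Chernoff bound $\Pr[\xi\ge x]\le2^{-x}$, valid for a sum $\xi$ of independent indicators and $x\ge6\,\E\xi$.

Given nonnegative circuits $u^1,\dots,u^k$, we write $C_j$ for the support of $u^j$ and say that $j$ \emph{covers} the rows in $C_j$. For $J\subseteq[k]$, the \emph{load} $h_e(J)$ is the number of $j\in J$ that cover $e$. We abbreviate $h:=h([k])$.

\section{Selecting circuits with little overlap.}\label{sec:select}

\begin{theorem}\label{thm:select}
There are nonnegative circuits $u^1,\dots,u^k$ with
\[
\frac{D^2}{16\Delta^2\ell^8\min\{m,\ \Delta^3n^2/D\}}-1\ \le\ k\ \le\ n
\]
such that every row $e$ satisfies $h_e\le\min\{1,\lceil y_e\rceil\}$ or $h_e\le y_e/2$.
\end{theorem}

Call a row \emph{small} if $y_e\le\ell^2$. Let $S$ be the set of small rows, let $B$ be a basis of $S$, and put $\psi(x):=\sum_{e\in B}x_e$ and $\vartheta:=2n\ell^2/D$. Let $y'$ maximize $\alpha-\psi/\vartheta$ over $\{x\in L:0\le x\le y\}$. Comparison with $y$ gives $\alpha(y')\ge D/2$. Comparison with $y'-\varepsilon x$ for small $\varepsilon>0$ gives
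\begin{equation}\label{eq:short}
\psi(x)\le\vartheta\,\alpha(x)\quad\text{for all nonnegative $x\in L$ whose support lies in that of $y'$.}
\end{equation}
Take a conformal decomposition of $y'$ into circuits $u^j$. Its coefficients sum to at least $N:=D/(2\Delta)\le n$. Scale them down to numbers $\lambda_j<1$ with sum $N$. The indices covering a row $e$ have total $\lambda$-weight at most $y_e$. For $i\ne j$, write $i\sim j$ if $C_i\cap C_j$ contains a small row.

\begin{lemma}\label{lem:conflict}
We have $\sum_{i\sim j}\lambda_i\lambda_j\le Q:=\ell^8\min\{m,\Delta^3n^2/D\}$, where the sum is over ordered pairs.
\end{lemma}

\begin{proof}
The sum is at most $\sum_{e\in S}y_e^2\le m\ell^4$. It remains to prove the second bound.

Let $J$ contain each $j$ independently with probability $1-\exp(-p\lambda_j)$. Let $Z$ be the set of small rows not covered by $J$, and put $\rho_i:=\rk Z-\rk(Z\setminus C_i)$. The derivative of $\E\rk Z$ with respect to $p$ is $-\sum_i\lambda_i\E\rho_i$, and $0\le\rk Z\le n$. We can therefore fix $p\in[1/(4\ell^2),1/(2\ell^2)]$ with
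\begin{equation}\label{eq:rho}
\textstyle\sum_i\lambda_i\,\E\rho_i\le4n\ell^2 .
\end{equation}
Each small row is then covered with probability at most $1/2$.

Call $j\in J$ \emph{essential} for a vector $v$ if it is the only member of $J$ covering some small row in the support of $v$. For fixed $v$, the probability that $v_Z=0$ and that $v$ has at least $r$ essential indices is at most $2^{-r}$. To see this, repeatedly take a small row in the support of $v$ that is not covered by the members of $J$ found so far. Inspect the uninspected indices covering it until a member of $J$ is found. Each search succeeds with conditional probability at most $1/2$. If $v_Z=0$, then all searches succeed and all essential indices are found.

The nonnegative $v\in\Lambda$ with $\psi(v)=\sigma$ have at most $n^\sigma$ distinct restrictions to $S$, and $v_S=0$ if $\sigma=0$. By a union bound, the following holds with probability at least $1-1/n$:
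\begin{equation}\label{eq:ess}
\text{each nonnegative $v\in\Lambda$ with $v_Z=0$ has at most $8\ell\psi(v)$ essential indices.}
\end{equation}

Assume~\eqref{eq:ess}, fix $i$, and let $J_i$ be the set of indices essential for $u^i$. Choose a set $P$ of $\rho_i$ rows in $Z\cap C_i$ that spans $Z$ together with $Z\setminus C_i$. The vector $u^i-\Delta\sum_{j\in J}u^j$ is nonpositive on the rows covered by $J$ and equals $u^i$ elsewhere. In a conformal decomposition of it, let $x'$ be the sum of the terms whose support meets $P$. Their coefficients sum to at most $\sum_{e\in P}u^i_e\le\rho_i\Delta$. The vector $x:=u^i-x'$ satisfies
\[
x\ge0,\qquad x_Z=0,\qquad \alpha(x)\le\Delta^2(1+\rho_i),
\]
and $x\ge u^i$ on the rows covered by $J$. Its support lies in that of $y'$.

Decompose $x=\sum_v\mu_vv$ conformally. Each $j\in J_i$ is the only member of $J$ covering some small row $e$ with $x_e\ge1$. So $j$ is essential for circuits $v$ of total coefficient at least $1/\Delta$. By~\eqref{eq:ess} and~\eqref{eq:short},
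\[
|J_i|\le8\ell\Delta\,\psi(x)\le8\ell\vartheta\Delta^3(1+\rho_i).
\]
On the other hand, $i\sim j$ implies $\Pr[j\in J_i]\ge p\lambda_j/4\ge\lambda_j/(16\ell^2)$. When~\eqref{eq:ess} fails we use $|J_i|\le n$. With~\eqref{eq:rho} this gives
\[
\sum_{i\sim j}\lambda_i\lambda_j\le16\ell^2\bigl(8\ell\vartheta\Delta^3(N+4n\ell^2)+N\bigr)=O(\ell^7\Delta^3n^2/D).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:select}]
Since $Q\ge\ell^8n$, we have $\varepsilon:=N/(2Q)\le1/12$. Select each $j$ independently with probability $\varepsilon\lambda_j$. The number of selected indices minus the number of selected pairs $i\sim j$ has expectation at least $\varepsilon N-\varepsilon^2Q=N^2/(4Q)$. The probability that some row $e\notin S$ receives load above $y_e/2$ is at most $m2^{-\ell^2/2}\le1/n$. So in some outcome this does not happen and the difference is at least $N^2/(4Q)-1$. Discard one index from each selected pair $i\sim j$.
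\end{proof}

The rest of the paper proves the following complement to Theorem~\ref{thm:select}.

\begin{theorem}\label{thm:assemble}
Let $u^1,\dots,u^k$ be nonnegative circuits with $q^4\ell^{20}\min\{n^{3/4},m^{2/3}\}\le k\le n$. Then there is a nonzero $z\in\Lambda$ with $0\le z\le2h$, and with $z_e\le h_e$ whenever $h_e\le1$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If Theorem~\ref{thm:assemble} applied to the circuits of Theorem~\ref{thm:select}, the resulting vector would contradict~\eqref{eq:empty}. Hence $k<q^4\ell^{20}\min\{n^{3/4},m^{2/3}\}$. The lower bound on $k$ now gives both $D^3=O(\Delta^9\ell^{28}n^{11/4})$ and $D^2=O(\Delta^6\ell^{28}m^{5/3})$.
\end{proof}

\begin{remark}
The assumption $b\in\Z^m$ enters only through the rounding $\lceil y\rceil$ in~\eqref{eq:empty}.
\end{remark}

\section{Splitting a circuit.}\label{sec:split}

We first round a point exactly on a unimodular set of coordinates, while the other coordinates move little. The proof combines the random walk of Lovett and Meka~\cite{LM}, a determinant estimate in the spirit of~\cite{Mat}, and Gomory's group argument~\cite{Gom}.

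\begin{lemma}\label{lem:round}
Let $\Gamma$ be a derived lattice and let $P$ be a set of coordinates with $\delta(\Gamma|_P)=1$. For each $x\in\spn\Gamma$ there is $z\in\Gamma$ with $\lfloor x_P\rfloor\le z_P\le\lceil x_P\rceil$ and $\|z-x\|_\infty=O(\Delta\ell^{3/2})$.
\end{lemma}

\begin{proof}
Let $\Gamma_0:=\{v\in\Gamma:v_P=0\}$, and fix a basis $B_0$ of its coordinate forms. Let $V$ be the space of all $v\in\spn\Gamma$ that vanish on $B_0$ and on each $e\in P$ with $x_e\in\Z$. Suppose $d:=\dim V\ge1$. Projection onto $P$ is injective on $V$, so there is a basis $B\subseteq P$ of coordinates for $V$. Write $v=Wv_B$ for $v\in V$, and give $V$ the norm $\|v_B\|_2$. The matrix $W$ contains an identity matrix and its maximal minors are at most $\Delta$ in absolute value. Hence so are all its minors.

Choose $i:=\lfloor d/2\rfloor+1$ rows of $W$ greedily, each as far as possible from the span of the previous ones. These distances are nonincreasing. By the Cauchy--Binet formula their product is at most $\binom di^{1/2}\Delta\le2^i\Delta$, so the last is at most $2\Delta$. The first $i-1$ rows therefore vanish on a subspace $V'\subseteq V$ of dimension at least $d/2$ on which $\|v\|_\infty\le2\Delta\|v_B\|_2$.

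Run a standard Brownian motion in $x+V'$, starting at $x$. Whenever a coordinate in $P$ becomes integral, freeze it and continue in the remaining subspace. Stop when that subspace has dimension at most $d/4$. The squared displacement never exceeds $d$, and until stopping it has drift at least $d/4$. So the expected stopping time is at most $4$, and the walk stops by time $8$ with probability at least $1/2$. Up to time $8$, each coordinate is a continuous martingale with quadratic variation at most $32\Delta^2$. It moves by more than $20\Delta\sqrt\ell$ with probability at most $2n^{-6}$. Thus some outcome moves all coordinates by $O(\Delta\sqrt\ell)$ and lowers $\dim V$ by at least $d/4$.

After $O(\ell)$ such rounds, $V=\{0\}$. The integral coordinates of $x_P$ then contain a basis for $\Gamma|_P$. As $\delta(\Gamma|_P)=1$, we get $x_P\in\Gamma|_P$. After a translation by a vector of $\Gamma$ we may assume $x\in\spn\Gamma_0$.

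Let $x'$ be a vertex of $\{v\in\spn\Gamma_0:\lfloor x\rfloor\le v\le\lceil x\rceil\}$. It is integral on a basis $B'$ for $\Gamma_0$. Let $\iota\le\Delta$ be the order of $\Z^{B'}/(\Gamma_0|_{B'})$. Every element of this group is a sum of fewer than $\iota$ unit vectors. By Cramer's rule, each unit vector lifts to a vector of $\spn\Gamma_0$ with entries at most $\Delta/\iota$ in absolute value. So some point of $\Gamma_0$ lies within distance $\Delta$ of $x'$.
\end{proof}

The next lemma is a version of the decomposition property of unimodular systems~\cite{BT} that also controls the remaining coordinates.

\begin{lemma}\label{lem:split}
Let $u\ge0$ be a circuit with support $C$, and let $X\subseteq[m]$ satisfy $\delta(\Lambda[C\cup X])<2\,\delta(\Lambda[X])$. Then $u=r^1+\dots+r^q$, where each $r^o\in\Lambda[C\cup X]$ has entries in $\{0,1\}$ outside $X$, and $\|r^1+\dots+r^o\|_\infty=O(q\ell^{5/2})$ for all $o\in[q]$.
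\end{lemma}

\begin{proof}
By~\eqref{eq:mult}, Lemma~\ref{lem:round} applies to $\Gamma=\Lambda[C\cup X]$ and $P=[m]\setminus X$. Put $z^0:=0$ and $z^q:=u$. Define the other $z^o$ by repeated bisection of $[0,q]$, obtaining $z^{(i+j)/2}$ by rounding $(z^i+z^j)/2$. Since $0\le u\le q$, induction shows that $z^j-z^i$ has entries in $[0,j-i]$ outside $X$ for every interval $[i,j]$ of the bisection. Also $\|z^o-ou/q\|_\infty=O(\Delta\ell^{3/2}\log q)$. Take $r^o:=z^o-z^{o-1}$.
\end{proof}

\section{Encoding the errors by short labels.}\label{sec:label}

Fix circuits as in Theorem~\ref{thm:assemble}, in an arbitrary order, and write $h^j:=h(\{j,\dots,k\})$. Let $\nu:=n$ if $n^{3/4}\le m^{2/3}$, and $\nu:=m$ otherwise. We call these the \emph{dense} and the \emph{sparse} case. Set
\begin{gather*}
R:=\lceil\ell^2\rceil,\qquad g:=\lceil q^8\ell^{40}\nu^2/k^2\rceil,\qquad T:=\lfloor k/(8Rg)\rfloor,\qquad \gamma:=q^{-2}\ell^{-6},\\
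\kappa:=\gamma\ell^{-4},\qquad \eta:=q\ell^4\sqrt g,\qquad t:=\eta/\kappa,\qquad t_0:=2\ell^2/\kappa .
\end{gather*}
The bounds on $k$ give
\begin{equation}\label{eq:par}
t_0\le t\le2q^7\ell^{34}\nu/k,\qquad \gamma T\ge\ell^2,\qquad\text{and}\quad T\ge t\ \text{ in the dense case.}
\end{equation}

\begin{theorem}\label{thm:label}
There are an interval $I\subseteq[k]$ and jointly distributed random objects $X\subseteq[m]$, $G\subseteq[k]$, $K\subseteq G\cap I$, $s\le\ell^4\nu t/k$, and
\[
r^{j,o}\in\Lambda,\qquad p^{j,o}\in\{0,1\}^m,\qquad \phi^{j,o}\in\Z^s\qquad(j\in K,\ o\in[q])
\]
with the following properties.
\begin{enumerate}
\item[(a)] $G$ contains each index independently with probability $1/T$, and w.h.p.\ $|K|=g$. Moreover, $\Pr[e\in X]\le2Rh^j_e/k$ for all rows $e$ and all $j\in I$.
\item[(b)] $\sum_or^{j,o}=\sum_op^{j,o}=u^j$ and $\sum_o\phi^{j,o}=0$. Each $r^{j,o}-p^{j,o}$ is supported in $X$. The partial sums over $o$ of $r^{j,o}-p^{j,o}$ and of $\phi^{j,o}$ have $\ell_\infty$-norm at most $q\ell^3$ and $n^3$, respectively.
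\item[(c)] Suppose $M\subseteq K$ has least element $i$, and $\sum_{j\in M}\phi^{j,o_j}=0$ for some $o_j\in[q]$. Then every row with $h^i_e\le t$ satisfies $\bigl|\sum_{j\in M}(r^{j,o_j}_e-p^{j,o_j}_e)\bigr|\le\kappa h^i_e$.
\end{enumerate}
\end{theorem}

In the dense case we need a few coordinates to control all the others. We find them by the sampling argument behind Dudley's packing bound~\cite{Dud}.

\begin{lemma}\label{lem:net}
Let $\Gamma$ be a derived lattice of rank $d$, and let $\beta\ge0$. There is a set $\Sigma$ of $O\bigl(\ell d+(\Delta\ell d/(\beta+1))^2\bigr)$ coordinates, containing a basis, such that every $v\in\spn\Gamma$ with $v_\Sigma\in\{0,1\}^\Sigma$ is integral and has all entries in $[-\beta,\beta+1]$.
\end{lemma}

\begin{proof}
We may assume $d\ge1$. Take a basis $B$ of coordinates with largest absolute determinant. Every coordinate form is a combination of those in $B$ with coefficients in $[-1,1]$. Let $B'$ contain each element of $B$ independently with probability $\min\{1,40\ell/(\beta+1)\}$. Two coefficient vectors that differ in more than $\beta/2$ places agree on $B'$ with probability at most $n^{-10}$. So we can fix $B'$ with $|B'|\le80\ell d/(\beta+1)$ on which no such pair agrees.

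Apply~\eqref{eq:count} to the vectors of $\Gamma$ that vanish on $B\setminus B'$. It shows that the coefficient vectors have at most $2\Delta^2|B'|^2+1$ restrictions to $B'$. Put $B$ into $\Sigma$, together with one coordinate for each restriction. For every coordinate $e$ there is then $f\in\Sigma$ with $|v_e-v_f|\le\beta\|v_B\|_\infty$ on $\spn\Gamma$.

Finally, the forms in $B$ generate a subgroup of index at most $\Delta$ in the group generated by all coordinate forms. After adding at most $\log_2\Delta$ coordinates, $\Sigma$ generates the whole group. This gives integrality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:label}]
\emph{The exceptional set.} Take consecutive intervals $I_1,\dots,I_R\subseteq[k]$ of size $\lfloor k/R\rfloor\ge k/(2R)$. Choose $j_a\in I_a$ uniformly and independently, and put $X_a:=\bigcup_{a'>a}C_{j_{a'}}$. By~\eqref{eq:mult}, the sequence $\delta(\Lambda[X_R]),\dots,\delta(\Lambda[X_0])$ is nondecreasing and lies in $[1,\Delta]$. So it grows by a factor of at least two in at most $\log_2\Delta$ steps. Hence for some $a$, the hypothesis of Lemma~\ref{lem:split} fails for $u^{j_a}$ and $X_a$ with probability at most $2/\ell$.

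Fix this $a$ and put $I:=I_a$, $X:=X_a$, and $j^*:=\max I$. Then
\begin{equation}\label{eq:hit}
\Pr[e\in X]\le h^{j^*}_e/|I|\qquad\text{for every row $e$.}
\end{equation}
By Markov's inequality, w.h.p.\ Lemma~\ref{lem:split} provides vectors $r^{j,o}$ for all but $|I|/4$ indices $j\in I$. For $e\notin X$ put $p^{j,o}_e:=r^{j,o}_e$. For $e\in X$ let $p^{j,1}_e,\dots,p^{j,q}_e\in\{0,1\}$ be any numbers with sum $u^j_e$. In the dense case some of these choices will be revised.

\smallskip
\emph{Labels in the sparse case.} Let $\phi^{j,o}$ be the restriction of $r^{j,o}-p^{j,o}$ to $\{e\in X:h^{j^*}_e\le t\}$. By~\eqref{eq:hit} this set has expected size $O(\ell^2mt/k)$. The sum in (c) is then zero.

\smallskip
\emph{Separation in the dense case.} A \emph{scale} is a number $\tau\in\{t_0,2t_0,4t_0,\dots\}$ with $\tau\le2t$. Fix a scale and put $\omega:=\tau/|I|$. From~\eqref{eq:par} and $k^4\ge q^{16}\ell^{80}n^3$ we get
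\begin{equation}\label{eq:small}
\ell\tau n\omega+q\ell t_0n\sqrt\omega=O(\ell^{-7}|I|),
\end{equation}
and in particular $\omega\le1/4$. For $Y\subseteq[m]$ and $j\in I$ define
\[
E_j:=\{e:h^j_e\le\tau\}\setminus Y,\qquad L_j:=L|_{E_j},\qquad d_j(Y):=\dim L_j[C_j]=\rk E_j-\rk(E_j\setminus C_j).
\]
The sets $E_j$ increase with $j$. We claim that for every $Y$,
\begin{equation}\label{eq:dim}
\textstyle\sum_{j\in I}d_j(Y)\le4\tau n .
\end{equation}
For each $j$ take $d_j(Y)$ rows of $E_j\cap C_j$ that are independent modulo $E_j\setminus C_j$. Mark each index independently with probability $1/(2\tau)$. Keep a row taken for $j$ if $j$ is marked and no later marked index covers it. This has probability at least $1/(4\tau)$. If $j$ is marked, then the rows kept for earlier indices lie in $E_j\setminus C_j$. So the kept rows are independent, which proves~\eqref{eq:dim}.

Now choose $\rho$ uniformly from $\{0,\dots,\lfloor1/(2\omega)\rfloor-1\}$, and let $Y$ be the union of $\rho$ independent copies of $X$, independent of $X$ itself. By~\eqref{eq:hit}, a row with $h^{j^*}_e\le\tau$ lies in $X$ with probability at most $\omega$, and in $Y$ with probability at most $1/2$. Let $\Sigma_j\subseteq E_j$ be given by Lemma~\ref{lem:net} for the lattice $(\Lambda|_{E_j})[C_j]$ and $\beta=\tau/t_0-1$. Let $B_j\subseteq\Sigma_j$ be a basis of coordinates for this lattice. Call $j$ \emph{separated} if
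\[
\Sigma_j\cap X=\emptyset\qquad\text{and}\qquad L_j[C_j\cup X]=L_j[C_j]+L_j[X].
\]
The sum is then direct, because $B_j\cap X=\emptyset$.

Given $Y$, the first condition fails with probability at most
\[
\min\{1,|\Sigma_j|\omega\}=O\bigl(\ell\omega+q\ell\sqrt\omega\,t_0/\tau\bigr)\,d_j(Y).
\]
In the second condition, the codimension of the right side in the left side is
\[
d_j(Y\cup X)-d_j(Y)+\dim(L_j[C_j]\cap L_j[X])\le d_j(Y\cup X)-d_j(Y)+|B_j\cap X| .
\]
Sum over $j$ and take expectations. The differences telescope in $\rho$, so by~\eqref{eq:dim} the result is $O(\tau n\omega)$. By~\eqref{eq:dim} and~\eqref{eq:small}, the expected number of indices in $I$ that are not separated is $O(\ell^{-7}|I|)$.

For each of the $O(\ell)$ scales draw $\lceil8\ell\rceil$ independent sets $Y$. W.h.p.\ all but $|I|/4$ indices of $I$ are separated for every pair $(\tau,Y)$, and we discard the others. Also w.h.p., for every scale $\tau$, each row with $h^{j^*}_e\le\tau$ is avoided by one of the sets $Y$ of that scale.

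\smallskip
\emph{Labels in the dense case.} For a remaining index $j$ and a pair $(\tau,Y)$, write
\[
r^{j,o}|_{E_j}=\tilde p^{j,o}+v^{j,o},\qquad \tilde p^{j,o}\in L_j[C_j],\quad v^{j,o}\in L_j[X].
\]
By uniqueness, $\sum_o\tilde p^{j,o}=u^j|_{E_j}$ and $\sum_ov^{j,o}=0$. Outside $X$, and so on $\Sigma_j$, the vector $\tilde p^{j,o}$ agrees with $r^{j,o}$. By Lemma~\ref{lem:net} it is integral with entries in $[1-\tau/t_0,\tau/t_0]$. For $\tau=t_0$ it is a $0/1$ vector. Whenever $h^j_e\le t_0$, redefine $p^{j,o}_e:=\tilde p^{j,o}_e$, using the first set $Y$ of scale $t_0$ that avoids $e$. This changes nothing outside $X$.

For each $(\tau,Y)$ choose, without reference to $X$, a basis $B$ of $E_{j^*}$ such that $B\cap E_j$ is a basis of $E_j$ for all $j\in I$. The label $\phi^{j,o}$ has one entry for each $(\tau,Y)$ and each $e\in B\cap X$. This entry is $v^{j,o}_e$ if $e\in E_j$, and $0$ otherwise. By~\eqref{eq:hit} the expected number of entries is $O(\ell^3nt/k)$.

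Let $M$, $i$, and $e$ be as in (c). Let $\tau$ be the least scale with $h^i_e\le\tau$, and let $Y$ be the first set of that scale avoiding $e$. The vector $\sum_{j\in M}v^{j,o_j}|_{E_i}\in L_i$ vanishes outside $X$. It also vanishes on $B\cap X\cap E_i$, since the labels sum to zero. So it vanishes on a basis and is zero. Thus $\sum_{j\in M}r^{j,o_j}_e=\sum_{j\in M}\tilde p^{j,o_j}_e$.

If $\tau=t_0$, then the sum in (c) is zero. Otherwise $\tau\le2h^i_e$, and the sum has absolute value at most
\[
h_e(M)\,\tau/t_0\le\kappa h^i_e\cdot h_e(M)/\ell^2.
\]
So (c) holds provided that $h_e(M)\le\ell^2$, which we arrange next.

\smallskip
\emph{The sets $G$ and $K$.} Draw $G$ independently of everything else. In the dense case $T\ge t$. So w.h.p., for every row $e$, the set $G$ contains at most $\ell^2$ of the last $\lfloor t\rfloor$ indices covering $e$. This gives the required bound on $h_e(M)$.

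In both cases, w.h.p.\ the labels have length $s\le\ell^4\nu t/k$, and at least $|I|/2\ge2gT$ indices remain. W.h.p.\ at least $g$ of these lie in $G$, and we let $K$ consist of $g$ of them. If any of the events above fails, put $K:=\emptyset$ and $s:=0$. Property (a) follows from~\eqref{eq:hit}. The norm bounds in (b) follow from Lemma~\ref{lem:split}, using $t\le T\le n$ in the dense case.
\end{proof}

\section{Assembling an integer point.}\label{sec:assemble}

Zero sums of labels give lattice vectors that are correct up to errors on rows of large load. We add up many of them, so that their correct parts outweigh the errors. The difficulty is that some circuits may take part in no zero sum, and discarding them lowers the loads. We therefore look for a subfamily that pays for its own errors.

Let $G\subseteq J\subseteq[k]$. A \emph{move} for $(J,G)$ is a pair $(z,\pi)\in\Lambda\times\Z^m$ with
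\[
0\le\pi\le h(G)\qquad\text{and}\qquad|z_e-\pi_e|\le\min\{\eta,\kappa h_e(J)\}\ \text{ for all rows $e$.}
\]
A \emph{scheme} on $J$ is a random triple $(G,z,\pi)$ such that
\begin{itemize}
\item $G$ contains each element of $J$ independently with probability $1/T$,
\item $(z,\pi)$ is a move for $(J,G)$, and
\item $\Pr[z_e\ne\pi_e]\le2Rh_e(J)/k$ for all rows $e$.
\end{itemize}
There are finitely many moves, so the vectors $\E\pi$ of all schemes on $J$ form a polytope. It contains $0$.

\begin{lemma}\label{lem:core}
Some nonempty $J\subseteq[k]$ has a scheme with $\E\pi\ge\gamma h(J)/T$.
\end{lemma}

The proof uses the rank argument for the Sperner capacity of directed cycles~\cite{Alon,Blo,CFGLS}. In $(\Z/q\Z)^U$ draw an arc from $\theta$ to $\theta'$ whenever $\theta'-\theta$ is a nonzero $0/1$ vector. We say that the arc \emph{advances} the coordinates in which $\theta$ and $\theta'$ differ.

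\begin{lemma}\label{lem:sperner}
Every subset of $(\Z/q\Z)^U$ with more than $(q-1)^{|U|}$ elements contains a directed cycle.
\end{lemma}

\begin{proof}
The identity minus the cyclic shift on $\R^q$ has rank $q-1$, so its $|U|$-fold tensor power has rank $(q-1)^{|U|}$. The principal submatrix of this power on an acyclic set, taken in topological order, is triangular with unit diagonal.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:core}]
Suppose the lemma is false, and let $J\ne\emptyset$. By separation there is $w\ge0$ such that every scheme on $J$ has
\[
w^\top\E\pi<\frac\gamma T\,w^\top h(J)\le\frac\gamma T\sum_{j\in J}w^\top u^j .
\]
Sort the numbers $w^\top u^j$ as $x_1\ge x_2\ge\cdots$, and let $i$ maximize $ix_i$. Then $0<\sum_jx_j\le2\ell\,ix_i$. Scale $w$ so that $x_i=1$, remove the $i$ indices with the largest values from $J$, and repeat.

Starting from $[k]$, this produces a partition into \emph{levels} $S_1,S_2,\dots$ and vectors $w_a\ge0$. With $J_a:=S_a\cup S_{a+1}\cup\cdots$, they satisfy
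\begin{equation}\label{eq:level}
w_a^\top u^j\ge1\ \text{ for $j\in S_a$},\qquad w_a^\top\E\pi<2\gamma\ell|S_a|/T\ \text{ for every scheme on $J_a$.}
\end{equation}
Order the circuits level by level and apply Theorem~\ref{thm:label}. Put $\varepsilon:=1/(q\ell^2)$. Call level $a$ \emph{served} if there is a move $(z,\pi)$ for $(J_a,G\cap J_a)$ such that $z-\pi$ is supported in $X$ and $w_a^\top\pi\ge\varepsilon|K\cap S_a|/q$. Let $U$ be the union of the sets $K\cap S_a$ over the levels that are not served. We claim that $|U|<g/2$ whenever $|K|=g$.

Assume instead that $|U|\ge g/2$. For $\theta\in(\Z/q\Z)^U$ define
\[
F(\theta):=\sum_{j\in U}\sum_{o=1}^{\theta_j}(r^{j,o}-p^{j,o}),\qquad\Phi(\theta):=\sum_{j\in U}\sum_{o=1}^{\theta_j}\phi^{j,o}.
\]
By (b), the representatives $0$ and $q$ for $\theta_j$ give the same values. For uniform $\theta$, Hoeffding's inequality gives $\Pr[|F_e-\E F_e|>\eta/2]\le2\exp(-\ell^2/8)$. So at least half of all points satisfy $\|F(\theta)-\E F\|_\infty\le\eta/2$, and we keep only these.

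For each level, color $(\Z/q\Z)^{U\cap S_a}$ so that every arc advancing at most $\varepsilon|U\cap S_a|$ coordinates has ends of different colors. One color suffices if $\varepsilon|U\cap S_a|<1$. Otherwise the underlying graph has maximum degree at most $2n^{\varepsilon|U\cap S_a|}$. In both cases $n^{2\varepsilon|U\cap S_a|}$ colors suffice.

Now color each kept point $\theta$ by $\Phi(\theta)$ together with the colors of its restrictions to the levels. We have $s\ell\le\ell^5\nu t/k\le g/(q\ell)$. So the number of colors is at most
\[
n^{5s+2\varepsilon|U|}\le\exp\bigl(12|U|/(q\ell)\bigr)<\tfrac12\exp(|U|/q).
\]
Some color class thus has more than $(q-1)^{|U|}$ points. By Lemma~\ref{lem:sperner} it contains a directed cycle.

Let $a$ be the first level on which the cycle is not constant. This level is not served. For an arc $\theta\to\theta'$ of the cycle, let $M\subseteq G\cap J_a$ be the set it advances, and let $o_j\in[q]$ represent $\theta'_j$. Put
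\[
z:=\sum_{j\in M}r^{j,o_j},\qquad\pi:=\sum_{j\in M}p^{j,o_j}.
\]
Then $z-\pi=F(\theta')-F(\theta)$ is supported in $X$ and has norm at most $\eta=\kappa t$. The labels sum to $\Phi(\theta')-\Phi(\theta)=0$. Together with (c), this shows that $(z,\pi)$ is a move for $(J_a,G\cap J_a)$.

Consider the arcs of the cycle that advance some index of $S_a$. By the coloring, each advances more than $\varepsilon|K\cap S_a|$ such indices. Along the cycle, each index $j$ uses every $o\in[q]$ equally often, and $\sum_ow_a^\top p^{j,o}\ge1$ for $j\in S_a$. So one of these arcs has $w_a^\top\pi\ge\varepsilon|K\cap S_a|/q$. Then level $a$ is served. This contradiction proves the claim.

For each level choose a move $(z^a,\pi^a)$ as follows. If the level is served and meets $K$, take a move that serves it, and otherwise take $(0,0)$. By (a), the triple $(G\cap J_a,z^a,\pi^a)$ is a scheme on $J_a$. The claim and~\eqref{eq:level} give
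\[
(1-o(1))\frac{g}{2q^2\ell^2}\le\sum_aw_a^\top\E\pi^a\le\frac{2\gamma\ell k}{T}=O\Bigl(\frac{g}{q^2\ell^3}\Bigr),
\]
which is impossible for large $n$.
\end{proof}

We will run the scheme on all parts of a random partition of $J$. The parts are dependent, but tail bounds of Chernoff type still hold.

\begin{lemma}\label{lem:tail}
Place each element of $J$ independently and uniformly in one of $G_1,\dots,G_T$. Let $\xi_1,\dots,\xi_T\in[0,\Theta]$ be independent given this partition, with the conditional law of $\xi_i$ depending only on $G_i$. Put $\xi:=\sum_i\xi_i$ and $\mu:=\E\xi$. Then for $x\ge0$,
\[
\Pr[\xi\le\mu/2]\le\exp\Bigl(-\frac{\mu}{16\Theta}\Bigr),\qquad\Pr[\xi\ge2\mu+x]\le\exp\Bigl(-\frac{x}{2\Theta}\Bigr).
\]
\end{lemma}

\begin{proof}
Carlen, Lieb, and Loss~\cite[Theorem 1.1]{CLL} proved that
\[
\E\prod_if_i(\sigma(i))\le\prod_i\bigl(\E f_i(\sigma(i))^2\bigr)^{1/2}
\]
for a uniform permutation $\sigma$ of $[T]$ and nonnegative functions $f_1,\dots,f_T$ on $[T]$. We may place an element of $J$ in the part with index $\sigma^{-1}(1)$. Applying the inequality to one element at a time gives $\E\prod_iF_i(G_i)\le\prod_i(\E F_i(G_i)^2)^{1/2}$ for all nonnegative functions $F_i$. Take $F_i:=\E[\exp(\pm\xi_i/(2\Theta))\mid G_i]$. Jensen's inequality and the convexity of $\exp$ yield
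\[
\E\exp\Bigl(\pm\frac{\xi}{2\Theta}\Bigr)\le\exp\Bigl(\frac{\mu}{2\Theta}\bigl(\exp(\pm1)-1\bigr)\Bigr).
\]
Both bounds now follow from Markov's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:assemble}]
Take $J$ and a scheme from Lemma~\ref{lem:core}, and partition $J$ as in Lemma~\ref{lem:tail}. Given the partition, draw $(z^i,\pi^i)$ independently from the scheme conditioned on $G=G_i$. Each triple $(G_i,z^i,\pi^i)$ has the law of the scheme. Put $z:=\sum_iz^i\in\Lambda$ and $\pi:=\sum_i\pi^i$. Then $0\le\pi\le h(J)$ and $\E\pi\ge\gamma h(J)$.

Fix a row $e$ and write $H:=h_e(J)$. If $\kappa H<1$, then $z_e=\pi_e\in[0,H]$ by integrality. This includes all rows with $h_e\le1$.

Now let $\kappa H\ge1$, that is, $\gamma H\ge\ell^4$. Put $\Theta:=6H/T+\ell^2$, which is at most $7\gamma H/\ell^2$ by~\eqref{eq:par}. We have $\Pr[h_e(G_i)>\Theta]\le2^{-\ell^2}$, so the variables $\min\{\pi^i_e,\Theta\}$ have total mean at least $\gamma H/2$. Apply Lemma~\ref{lem:tail} to these variables and to the indicators of $z^i_e\ne\pi^i_e$. With probability $1-\exp(-\Omega(\ell^2))$ we obtain
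\[
\pi_e\ge\gamma H/4\qquad\text{and}\qquad|\{i:z^i_e\ne\pi^i_e\}|\le\frac{4RTH}{k}+\ell^2\le\frac{H}{2g}+\ell^2 .
\]
In that event,
\[
|z_e-\pi_e|\le\frac{\eta H}{2g}+\kappa H\ell^2=o(\gamma H),
\]
since $\eta/g\le q^{-3}\ell^{-16}$. Hence $0<z_e\le2H$.

As $m\le3n^4$, w.h.p.\ this holds for all rows with $\kappa H\ge1$ at once. If such a row exists, then $z\ne0$ and we are done. If none exists, then $z=\pi$ always, and $\E\pi\ne0$ provides an outcome with $z\ne0$.
\end{proof}

\end{document}
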